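\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\Acal{\mathcal{A}}
\def\Ccal{\mathcal{C}}
\def\Ecal{\mathcal{E}}
\def\Lcal{\mathcal{L}}
\def\Ocal{\mathcal{O}}
\def\Cred{\Ccal_{\mathrm{red}}}
\def\Alt{\operatorname{Alt}}
\def\Des{\operatorname{Des}}
\def\tr{\operatorname{tr}}
\def\eps{\epsilon}
\def\JW{{}^J W}

\begin{document}
\title{Euler products for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 20F55. Secondary: 20C08, 11M41.}
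\keywords{Coxeter groups, growth series, straight elements, Ihara zeta function, Perron numbers.}

\begin{abstract}
We factor the determinant of the twisted growth series of an infinite Coxeter group into an Euler product over straight conjugacy classes and factors coming from finite parabolic subgroups. For affine groups, this proves a conjecture of Kang--McCallum. For indefinite groups, we deduce a prime geodesic theorem and show that the growth rate is a Perron number, as Kellerhals--Perren conjectured for hyperbolic reflection groups.
\end{abstract}

\maketitle

\section*{Introduction}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $W(u)=\sum_{w\in W}u^{\ell(w)}$ be its growth series. An element $w\neq1$ is called \emph{straight} if $\ell(w^k)=k\ell(w)$ for all $k\geq1$. Conjugacy classes of straight elements are combinatorial analogs of closed geodesics. We show that they index an Euler product for $W(u)$, and that this product survives twisting by any representation of the Hecke algebra. For the infinite dihedral group, this is a form of Ihara's formula for the zeta function of a graph~\cite{Ihara,Bass92}.

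Precise statements are given in Section~\ref{sec:main}. When $W$ is an affine Weyl group acting on an $n$-dimensional space, the product has $n$ factors, one for each fundamental coweight (Theorem~\ref{thm:affine}). A formula of this shape was conjectured by Kang and McCallum~\cite{KM}. When $W$ is irreducible and neither finite nor affine, every primitive straight class of full support contributes exactly one factor (Theorem~\ref{thm:indef}).

Our main application is to the growth rate $\lambda$ of $W$. Kellerhals and Perren~\cite{KP} conjectured that $\lambda$ is a Perron number when $W$ is a cocompact hyperbolic reflection group. We prove this for every Coxeter system of exponential growth (Corollary~\ref{cor:perron}). As in the proof of the prime number theorem, the Euler product is used to exclude singularities on the critical circle.

The geometric input comes from the work of Galashin and George~\cite{GG} on bipartite graphs in a torus. They straighten an affine permutation $g$ by the linear differential equation $\dot y=gy-y$, which never creates crossings, and then study the freedom that remains. We run the same equation in the Tits cone of an arbitrary Coxeter group and use it to compute the exponents in the Euler product.

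\section{Main results}\label{sec:main}
We define twisted growth series in Section~\ref{sec:twisted}, state the product formulas in Sections~\ref{sec:main_affine} and~\ref{sec:main_indef}, and turn to growth rates in Section~\ref{sec:main_growth}.

\subsection{Twisted growth series}\label{sec:twisted}
Let $\rho=(T_s)_{s\in S}$ be a family of complex square matrices satisfying the braid relations of $(W,S)$. For instance, $\rho$ may be a finite-dimensional representation of a Hecke algebra of $W$ with arbitrary parameters. For a reduced word $w=s_1\cdots s_l$, set $T_w:=T_{s_1}\cdots T_{s_l}$.

\begin{definition}
For $J\subset S$, let $W_J$ be the subgroup generated by $J$, and let
\[
P_J(\rho,u):=\sum_{w\in W_J}u^{\ell(w)}T_w,\qquad
\Alt_J(\rho,u):=\prod_{I\subset J}\det P_I(\rho,u)^{(-1)^{|J\setminus I|}}\in\CC[[u]].
\]
We write $\Alt_J(u)$ when all $T_s$ are equal to the scalar $1$.
\end{definition}
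By inclusion--exclusion,
\begin{equation}\label{eq:mobius}
\det P_S(\rho,u)=\prod_{J\subset S}\Alt_J(\rho,u).
\end{equation}
If $W_J=W_{J_1}\times W_{J_2}$ with $J_1,J_2\neq\emptyset$, then $P_I=P_{I\cap J_1}P_{I\cap J_2}$ for $I\subset J$, and so $\Alt_J=1$. Up to factors coming from finite groups, it therefore suffices to compute $\Alt_S$ when $W$ is infinite and irreducible. Such a group is called \emph{indefinite} if it is not affine.

A \emph{straight class} is the set of all straight elements conjugate to a given straight element. A \emph{cyclic shift} moves the first letter of a reduced word to the end, or the last letter to the front. Cyclic shifts preserve straightness, and any two elements of a straight class are related by a sequence of cyclic shifts~\cite[Theorem~A]{Mar}. Thus the length of a straight element $w$, its \emph{support} (the set of letters in a reduced word), and the polynomial $\det(1-u^{\ell(w)}T_w)$ depend only on its straight class $[w]$.

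\subsection{Affine groups}\label{sec:main_affine}
Let $\Phi_0$ be a reduced irreducible crystallographic root system with simple roots $a_1,\dots,a_n$, fundamental coweights $\omega_1,\dots,\omega_n$, Weyl group $W_0$, and coroot lattice $Q^\vee$. Let $W=Q^\vee\rtimes W_0$.

For $1\leq i\leq n$, the reflecting hyperplanes parallel to $\omega_i$ cut the space into \emph{tubes}. The group $W^{(i)}$ generated by the corresponding reflections permutes the tubes simply transitively. Fix a tube, and let $g_i$ be the unique element that preserves it and lies in the $W^{(i)}$-coset of the translation by $a_i^\vee$. The conjugacy class of $g_i$ does not depend on the tube. Set
\[
d_i:=\sum_{a\in\Phi_0:\ \langle a,\omega_i\rangle>0}\langle a,a_i^\vee\rangle.
\]

\begin{theorem}\label{thm:affine}
Each $g_i$ is conjugate to a straight element $w_i$ of length $d_i$, and for every $\rho$,
\[
\Alt_S(\rho,u)=\prod_{i=1}^n\det\big(1-u^{d_i}T_{w_i}\big)^{-1}.
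\]
\end{theorem}

\begin{example}
In type $\widetilde A_n$, all $d_i$ are equal to $n+1$. In type $\widetilde G_2$ they are $3,5$, and in type $\widetilde E_8$ they are $9,11,13,14,17,19,23,29$.
\end{example}

\subsection{Indefinite groups}\label{sec:main_indef}
A straight class is \emph{primitive} if it is not of the form $[w^k]$ with $w$ straight and $k\geq2$.

\begin{theorem}\label{thm:indef}
Let $W$ be indefinite. For every $\rho$,
\[
\Alt_S(\rho,u)=\prod_{[w]}\det\big(1-u^{\ell(w)}T_w\big)^{-1},
\]
where $[w]$ runs over the primitive straight classes with support $S$.
\end{theorem}

\begin{example}
For the $(2,3,7)$ triangle group, we have
\[
\Alt_S(u)^{-1}=\frac{1+u-u^3-u^4-u^5-u^6-u^7+u^9+u^{10}}{1+u},
\]
with Lehmer's polynomial in the numerator. This series factors as
\[
(1-u^3)(1-u^5)(1-u^7)(1-u^{11})(1-u^{13})(1-u^{16})\cdots,
\]
so the shortest primitive straight classes have lengths $3,5,7,11,13,16$.
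\end{example}

\begin{remark}
Consider a finite quotient of a locally finite building of type $(W,S)$ by a type-preserving group acting freely on chambers, and let $T_s$ be the $s$-adjacency operator on its chambers. Then $\tr T_w^k$ counts closed galleries whose type is the $k$-th power of a fixed reduced word for $w$. For straight $w$, these galleries lift to bi-infinite geodesics. Theorems~\ref{thm:affine} and~\ref{thm:indef} are thus Ihara formulas for buildings.
\end{remark}

\subsection{Growth rates}\label{sec:main_growth}
Write $W(u)=\sum_n\gamma_nu^n$. This is a rational function~\cite{Ste}. The \emph{growth rate} of $(W,S)$ is $\lambda:=\lim\gamma_n^{1/n}$, and $\lambda>1$ for indefinite $W$~\cite{dlH}. A \emph{Perron number} is a real algebraic integer $\lambda>1$ whose other Galois conjugates have modulus strictly less than $\lambda$.

\begin{theorem}\label{thm:growth}
Let $W$ be indefinite.
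\begin{enumerate}
\item In the disk $|u|\leq1/\lambda$, the function $W(u)$ has no zeros, and its only pole is a simple pole at $1/\lambda$.
\item The number of primitive straight classes of length $n$ with support $S$ equals $\lambda^n/n+O(\theta^n)$ for some $\theta<\lambda$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:perron}
For any Coxeter system $(W,S)$ with $S$ finite and $W$ infinite, the growth rate is either $1$ or a Perron number.
\end{corollary}
In particular, the reflection group of a finite-volume hyperbolic Coxeter polyhedron of any dimension $\geq2$ has Perron growth rate. The conjecture in~\cite{KP} also makes predictions about the remaining poles of $W(u)$, which we do not address.

\subsection{Overview of the proof}
The logarithmic derivative of $\Alt_S$ is a sum of traces of positive braids, taken up to cyclic rotation. In Section~\ref{sec:flow}, we use the equation $\dot y=gy-y$ to show that the set of points in the Tits cone with a straight $g$-orbit is contractible. In Section~\ref{sec:reduction}, we show that non-straight braids cancel. The coefficient of a straight class is then a sum of Euler characteristics of subgroups of a centralizer, which we evaluate in Section~\ref{sec:product}. In Section~\ref{sec:growth}, we construct many straight classes of every large length and deduce Theorem~\ref{thm:growth}.

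\subsection{Previous results}
Kang and McCallum~\cite{KM} proved their formula for $n\leq2$ by factoring $W$ explicitly; see~\cite{KL} for related zeta functions. We understand that type $\widetilde A_n$ has been treated by Kang and Yu. We know of no earlier proof covering all affine types, and of no earlier form of Theorem~\ref{thm:indef} for general $W$.

Corollary~\ref{cor:perron} was known for hyperbolic reflection groups in dimensions two and three (see~\cite{Parry,Yuk}) and for various special families, including right-angled and $\infty$-spanned groups~\cite{KT1,KT2}. Conjugacy growth of Coxeter groups is studied up to multiplicative constants in~\cite{CG}. Theorem~\ref{thm:growth} counts only straight classes, but it gives the exact constant and an exponentially smaller error term.

The differential equation is taken from~\cite[Section~4.4]{GG}, where the authors remark that their argument does not appear to extend to arbitrary Coxeter groups. We replace their eigenvalue analysis by the identity~\eqref{eq:poisson}. A gradient flow was used earlier for finite and affine groups by He and Nie~\cite{HN12,HN14}. The classification of roots by their behavior under the powers of $g$ is due to Krammer~\cite{Kra}. Section~\ref{sec:reduction} uses B\'edard's recursion~\cite{Bed}, a coloring of walls as in~\cite{DJ}, and the action of Frobenius on traces, in the spirit of~\cite{Bass76}.

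\section{Straightening in the Tits cone}\label{sec:flow}
In this section, we evaluate a certain alternating sum over a straight class; see Corollary~\ref{cor:chi}.

\subsection{Background and notation}
We refer to~\cite{AB} for the following facts. A product $x_1\cdots x_k$ in $W$ is \emph{reduced} if its length is $\sum\ell(x_i)$; we then call $x_1$ a \emph{prefix} and $x_k$ a \emph{suffix}. A subset $K\subset S$ is \emph{spherical} if $W_K$ is finite, in which case $w_K$ denotes its longest element. The set $\Des(x):=\{s\in S\mid\ell(sx)<\ell(x)\}$ is spherical, and $w_K$ is a prefix of $x$ if and only if $K\subset\Des(x)$.

Let $V$ be the geometric representation, with simple roots $\alpha_s$, invariant form $B$, and root system $\Phi$. We view roots as functions on $V^*$. Let $C_K\subset V^*$ be given by $\alpha_s=0$ for $s\in K$ and $\alpha_s>0$ for $s\notin K$, and let $C:=C_\emptyset$. The \emph{cells} $vC_K$, with $v\in W$ and $K$ spherical, partition an open convex cone $U$, the interior of the Tits cone. The cells $vC$ are the \emph{chambers}.

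The group $W$ acts properly on $U$, and the \emph{walls} $H_\alpha:=\{y\in U\mid\alpha(y)=0\}$ form a locally finite family. Let $N(x)$ be the set of roots that are positive on $C$ and negative on $xC$. We have $|N(x)|=\ell(x)$, and $N(xx')=N(x)\sqcup xN(x')$ when $xx'$ is reduced.

\subsection{Rising roots}
Fix $g\in W$. A root is \emph{periodic} if its $\langle g\rangle$-orbit is finite.

\begin{lemma}\label{lem:tails}
Let $\alpha$ be a non-periodic root and let $Q\subset U$ be compact. There exist $\eps>0$ and $k_0$ such that $|\alpha(g^ky)|\geq\eps$ for all $y\in Q$ and $|k|\geq k_0$. The sign of $\alpha(g^ky)$ is the same for all $y\in Q$ and $k\geq k_0$, and likewise for $k\leq-k_0$.
\end{lemma}
\begin{proof}
Choose a norm on $V^*$. Let $Q'\subset U$ be a closed $\eta$-neighborhood of the convex hull of $Q\cup gQ$, for some small $\eta>0$. The walls of the roots $g^{-k}\alpha$ are distinct, so they miss $Q'$ for large $|k|$. For such $k$, the root $g^{-k}\alpha$ has constant sign on $Q\cup gQ$ and has absolute value at least $\eta\|g^{-k}\alpha\|$ there. The norms of roots are bounded away from zero because $B(\beta,\beta)=1$ for $\beta\in\Phi$.
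\end{proof}

We call $\alpha$ \emph{rising} if $\alpha(g^ky)$ is negative for $k\ll0$ and positive for $k\gg0$. By Lemma~\ref{lem:tails}, the set $A=A(g)$ of rising roots does not depend on $y\in U$, and $A(g^k)=A(g)$ for $k\geq1$. Each $\langle g\rangle$-orbit in $A$ is infinite and meets $-N(g)$, so there are finitely many orbits.

\begin{definition}
A pair $(g,R)$, where $g\neq1$ and $R\subset\Phi$, is \emph{admissible} if $gR=R$, if $\Phi=R\sqcup-R\sqcup A\sqcup-A$, and if the convex cone $\Omega:=\{y\in U\mid\alpha(y)>0\text{ for all }\alpha\in R\}$ is nonempty. In this case, we set
\begin{align*}
Y&:=\{y\in\Omega\mid\text{for all $\alpha\in A$, if $\alpha(y)\geq0$ then $\alpha(gy)>0$}\},\\
Z&:=\{h\in W\mid hg=gh\text{ and }hR=R\}.
\end{align*}
\end{definition}

The set $Y$ is a union of cells. If it contains a cell, then it contains all cells having that cell as a face, so $Y$ is open. The group $Z$ preserves $A$ and $Y$. The pair $(g^{-1},R)$ is also admissible and has the same set $Y$.

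An element $g\neq1$ is straight if and only if every root changes sign at most once along the chambers $g^kC$, $k\in\Z$. For straight $g$, let $R(g)$ be the set of roots positive on all these chambers; equivalently, $R(g)$ consists of the positive roots outside $\pm A$. Then $(g,R(g))$ is admissible and $C\subset Y$. We denote the associated group by $Z(g)$.

Conversely, let $(g,R)$ be admissible and let $vC\subset Y$. Every root changes sign at most once along the chambers $g^kvC$, and each orbit in $A$ contributes exactly one wall separating $vC$ from $gvC$. Thus $x=v^{-1}gv$ is straight, and
\begin{equation}\label{eq:conj}
\ell(x)=|\langle g\rangle\backslash A|,\qquad R(x)=v^{-1}R,\qquad Z(x)=v^{-1}Zv.
\end{equation}

\subsection{The flow}
Following~\cite{GG}, consider the equation $\dot y=gy-y$. Its solution is
\[
\phi_t(y)=\sum_{i\geq0}p_i(t)\,g^iy,\qquad\text{where }p_i(t):=e^{-t}\frac{t^i}{i!}.
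\]

\begin{proposition}\label{prop:flow}
Let $(g,R)$ be admissible.
\begin{enumerate}
\item We have $\phi_t(Y)\subset Y$ for all $t\geq0$.
\item For each compact $Q\subset\Omega$, we have $\phi_t(Q)\subset Y$ for all sufficiently large $t$.
\item The set $Y$ is nonempty and contractible, and so is $Y_\alpha:=Y\cap H_\alpha$ for each $\alpha\in A$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $U+\overline U\subset U$ and $gR=R$, the flow preserves $\Omega$. Let $y\in\Omega$, $\alpha\in A$, and $t>0$. Set $a_k:=\alpha(g^ky)$ and $b_k:=\alpha(g^k\phi_t(y))$. The relation $tp_{i-1}(t)=ip_i(t)$ gives
\begin{equation}\label{eq:poisson}
t\,b_{k+1}+k\,b_k=\sum_{i\geq0}p_i(t)\,(k+i)\,a_{k+i}.
\end{equation}
Suppose that $a_k>0$ for all $k>0$, and that the right-hand side of~\eqref{eq:poisson} is positive for all $k$. Then $b_k\geq0$ implies $b_{k+1}>0$. Indeed, for $k\geq0$ the number $b_{k+1}$ is an average of positive numbers, and for $k<0$ we use~\eqref{eq:poisson}. In other words, $\phi_t(y)$ satisfies the condition defining $Y$ for all roots in the orbit of $\alpha$. Note that we may shift the sequence $(a_k)$ by choosing another root in this orbit.

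For (1), let $y\in Y$, and shift so that $a_k<0$ exactly when $k<0$. Then $ka_k>0$ for all $k\neq0$, so both hypotheses hold.

For (2), we use Lemma~\ref{lem:tails} to shift so that, for all $y\in Q$, we have $a_k\geq\eps$ for $k>0$ and $a_k\leq-\eps$ for $k\leq-k_1$, for some $k_1\geq1$. Then $ka_k\geq\eps$ for all but $k_1$ values of $k$. For those values, $ka_k\geq-M$ with a constant $M\geq0$ independent of $y\in Q$. The right-hand side of~\eqref{eq:poisson} is therefore at least $\eps-k_1(\eps+M)\max_ip_i(t)$. This is positive for large $t$, because $\max_ip_i(t)\to0$. Since $A$ has finitely many orbits, (2) follows.

By (2), $Y$ is nonempty. A map from a sphere to $Y$ extends to a map from a ball to $\Omega$. For large $t$, the map $\phi_t$ sends this ball into $Y$, and the sphere stays in $Y$ throughout by (1). Thus all homotopy groups of the open set $Y$ vanish, and $Y$ is contractible.

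Finally, let $\alpha\in A$ and $y\in Y$ with $\alpha(y)\leq0$. The function $t\mapsto\alpha(\phi_t(y))$ is positive for large $t$ by Lemma~\ref{lem:tails}. At each of its zeros, its derivative is $\alpha(g\phi_t(y))>0$. So it has a unique zero, which depends continuously on $y$. Stopping the flow there gives a deformation retraction of $Y\cap\{\alpha\leq0\}$ onto $Y_\alpha$. The flow of $g^{-1}$ does the same for $Y\cap\{\alpha\geq0\}$, so $Y_\alpha$ is a deformation retract of $Y$.
\end{proof}

\subsection{Counting cells}
Let $g$ be straight, let $R=R(g)$, and let $L:=\{v\in W\mid vC\subset Y\}$.

\begin{lemma}\label{lem:cells}\
\begin{enumerate}
\item The map $(v,K)\mapsto vC_K$ is a bijection from the set of pairs with $v\in L$ and $K\subset\Des(v^{-1}gv)$ to the set of cells of $Y$. In particular, $Z$ acts freely on the cells of $Y$.
\item The map $v\mapsto v^{-1}gv$ induces a bijection $Z\backslash L\to[g]$.
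\end{enumerate}
\end{lemma}
\begin{proof}
Let $y\in Y$. Every root vanishing at $y$ lies in $\pm A$, and those in $A$ are positive at $gy$. Hence, for small $\eta>0$, the point $y-\eta gy$ lies in a chamber $vC\subset Y$. Among the chambers whose closure contains $y$, this is the only one on which all rising roots vanishing at $y$ are negative. Let $K$ be such that $y\in vC_K$. For $s\in K$, the root $-v\alpha_s$ is rising, so it is positive at $gy$ and therefore on $gvC$. Thus $K\subset\Des(v^{-1}gv)$.

Conversely, let $v\in L$, $K\subset\Des(v^{-1}gv)$, and $y\in vC_K$. Every wall through $y$ separates $vC$ from $gvC$. So the roots vanishing at $y$ lie in $\pm A$, and those in $A$ are negative on $vC$ and positive on $gvC$. In particular, $y\in\Omega$. Let $\alpha\in A$ satisfy $\alpha(y)\geq0$. Whether or not $\alpha(y)=0$, the root $\alpha$ is positive on $gvC$. The rising root $g^{-1}\alpha$ is then positive on $vC$, so it does not vanish at $y$, and $\alpha(gy)>0$. Thus $y\in Y$, and the two constructions are mutually inverse. This proves (1).

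By (1), two chambers of $Y$ that share a codimension one cell of $Y$ yield elements related by a cyclic shift. Applying (1) to $g$ and to $g^{-1}$, we see that every cyclic shift of $v^{-1}gv$, $v\in L$, arises in this way. The connected open set $Y$ stays connected after removing the cells of codimension at least two. Hence the image of $L$ is $[g]$. If $v,v'\in L$ have the same image, then $v'v^{-1}$ commutes with $g$, and it preserves $R$ by~\eqref{eq:conj}.
\end{proof}

Since $Z$ acts freely on a contractible manifold, it is torsion-free. For $\alpha\in A$, let $Z_\alpha$ be the stabilizer of $\alpha$ in $Z$. By Proposition~\ref{prop:flow}, the manifold $Z_\alpha\backslash Y_\alpha$ is a classifying space for $Z_\alpha$. We denote its Euler characteristic by $\chi(Z_\alpha)$.

\begin{corollary}\label{cor:chi}
For every straight element $g$,
\[
\sum_{x\in[g]}\ \sum_{K\subset\Des(x)}(-1)^{|K|-1}\ell(w_K)=\sum_{\alpha\in Z\backslash A}\chi(Z_\alpha).
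\]
\end{corollary}
\begin{proof}
Exactly $\ell(w_K)$ rising roots $\alpha$ vanish on a cell $vC_K\subset Y$, and this cell has codimension $|K|-1$ in each such $Y_\alpha$. By Lemma~\ref{lem:cells}, the left-hand side counts the finitely many cells of the manifolds $Z_\alpha\backslash Y_\alpha$, $\alpha\in Z\backslash A$, with sign $(-1)^{\operatorname{codim}}$. Counting with sign $(-1)^{\dim}$ would give the compactly supported Euler characteristic. The claim follows by Poincar\'e duality with $\Z/2\Z$ coefficients.
\end{proof}

\section{Reduction to straight classes}\label{sec:reduction}
Throughout this section, $W$ is infinite. Our aim is the following formula.

\begin{proposition}\label{prop:logder}
For every $\rho$,
\[
u\frac{d}{du}\log\Alt_S(\rho,u)=\sum_{[g]}\xi(g)\,u^{\ell(g)}\tr T_g,\qquad\text{where }\ \xi(g):=\sum_{\alpha\in Z(g)\backslash A(g)}\chi(Z(g)_\alpha),
\]
and $[g]$ runs over all straight classes with support $S$.
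\end{proposition}

\subsection{Cyclic classes of positive braids}
A \emph{positive braid} is a word in $S$ modulo the braid relations. Each $w\in W$ lifts to a positive braid $t_w$, and braids of this form are called \emph{reduced}. Let $\Acal$ be the ring of possibly infinite integer combinations of positive braids. It has a derivation $\partial$ that multiplies each braid by its length.

\emph{Cyclic classes} are the classes of the equivalence relation on positive braids generated by $\beta\beta'\sim\beta'\beta$. Let $\Ccal$ be the group of possibly infinite integer combinations of cyclic classes. The natural map $\Acal\to\Ccal$, $X\mapsto\langle X\rangle$, satisfies $\langle XX'\rangle=\langle X'X\rangle$. For $X$ with constant term $1$, set $\Lcal(X):=\langle X^{-1}\partial X\rangle$, so that $\Lcal(XX')=\Lcal(X)+\Lcal(X')$. Define
\[
P_J:=\sum_{w\in W_J}t_w,\qquad\Theta_J:=P_J^{-1}\partial P_J,\qquad\Xi:=\sum_{J\subset S}(-1)^{|S\setminus J|}\Lcal(P_J).
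\]
Substituting $uT_s$ for $t_s$ and taking the trace sends $\Xi$ to $u\frac d{du}\log\Alt_S(\rho,u)$. Setting $t_s=0$ for $s\notin J$ sends $\Lcal(P_S)$ to $\Lcal(P_J)$. Hence $\Xi$ is the part of $\Lcal(P_S)$ formed by the classes with support $S$.

\subsection{Reduction to reduced braids}
Let $\Ccal_{\mathrm{red}}\subset\Ccal$ consist of the combinations of those classes that contain a reduced braid.

\begin{lemma}\label{lem:reduced}
We have $\Xi\in\Cred$.
\end{lemma}
\begin{proof}
In this proof, $I,J,K$ denote spherical subsets, and $\equiv$ denotes equality modulo $\Cred$. Let $e_J:=\sum_{K\supset J}(-1)^{|K\setminus J|}$. If $I$ and $D$ are disjoint and $I\cup D$ is spherical, then exchanging the order of summation gives
\begin{equation}\label{eq:eJ}
\sum_{I\subset J\subset S\setminus D}e_J=\sum_{K:\ K\setminus D=I}(-1)^{|K\setminus I|}=\begin{cases}1,&\text{if }D=\emptyset,\\0,&\text{otherwise.}\end{cases}
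\end{equation}
Let $\JW:=\{x\in W\mid\Des(x)\cap J=\emptyset\}$, so that $P_S=P_J\sum_{x\in\JW}t_x$. Taking $I=\emptyset$ and $D=\Des(x)$ in~\eqref{eq:eJ}, we get the noncommutative form $P_S^{-1}=\sum_Je_JP_J^{-1}$ of Steinberg's formula. By the Leibniz rule,
\begin{equation}\label{eq:step1}
\Lcal(P_S)=\sum_Je_J\langle P_J^{-1}\partial P_S\rangle\equiv\sum_Je_J\sum_{x\in\JW}\langle\Theta_Jt_x\rangle.
\end{equation}

Fix $J$. Let $dW_K$ be a coset meeting $\JW$, with $d$ its shortest element, so that $d\in\JW$. Set $K':=K\cap d^{-1}Jd$ and $K^+:=dK'd^{-1}$. By the standard description of double cosets, $W_J\cap dW_Kd^{-1}=W_{K^+}$ and $dW_K\cap\JW=d\,(W_K\cap{}^{K'}W)$. The sum of $t_x$ over the latter set is $t_dX$, where $P_K=P_{K'}X$. Since $t_dt_s=t_{dsd^{-1}}t_d$ for $s\in K'$, we obtain
\begin{equation}\label{eq:step2}
\langle\Theta_Kt_dX\rangle=\langle t_dP_{K'}^{-1}\partial P_K\rangle=\langle t_d\Theta_{K'}X\rangle+\langle t_d\,\partial X\rangle\equiv\langle\Theta_{K^+}t_dX\rangle.
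\end{equation}

We iterate this. For $x\in\JW$, consider the decreasing sequence of groups $G_i(x):=\bigcap_{k=0}^ix^kW_Jx^{-k}$. We claim that for each $i$, the set $\JW$ is partitioned into blocks $dW_K\cap\JW$ on which $G_i(x)=W_K$. For $i=0$, take the cosets of $W_J$. On a block for $i$, we have $G_{i+1}(x)=W_J\cap xW_Kx^{-1}=W_{K^+}$. Thus $K^+\subset K$, and splitting the block along the cosets of $W_{K^+}$ gives the blocks for $i+1$.

The sequence $G_i(x)$ stabilizes after at most $|S|$ steps, at a group $W_{I(J,x)}$ normalized by $x$. Since $x\in\JW$, the element $x^{-1}$ permutes the positive roots of this group, and hence its simple roots. It follows that $I(J,x)$ is the largest subset $I\subset J$ with $xIx^{-1}=I$. Applying~\eqref{eq:step2} to all blocks at each step, we turn~\eqref{eq:step1} into
\begin{equation}\label{eq:step3}
\Lcal(P_S)\equiv\sum_{x\in W}\ \sum_{J\subset S\setminus\Des(x)}e_J\langle\Theta_{I(J,x)}t_x\rangle.
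\end{equation}

Fix $x\neq1$, and let $I\subset S\setminus\Des(x)$ satisfy $xIx^{-1}=I$. The element $w_Ix=xw_I$ has both $w_I$ and $x$ as prefixes, so $I\cup\Des(x)$ is spherical. By~\eqref{eq:eJ}, the sum of $e_J$ over those $J\subset S\setminus\Des(x)$ with $I(J,x)\supset I$ is zero. By downward induction on $I$, so is the sum over those with $I(J,x)=I$. Hence only $x=1$ contributes to~\eqref{eq:step3}, and $\Lcal(P_S)\equiv\sum_Je_J\Lcal(P_J)$. The right-hand side has no terms with support $S$, because $W$ is infinite.
\end{proof}

\subsection{Colors and backtracks}\label{sec:colors}
By Selberg's lemma, $W$ has a torsion-free normal subgroup $\Gamma$ of finite index $m$. The \emph{color} of a root or a wall is the image of its reflection in $W/\Gamma$. The group $W$ permutes the colors. Distinct walls of the same color are disjoint, since the product of their reflections has infinite order and so fixes no point of $U$.

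A nonempty word $\beta$ of length $n$, repeated periodically, defines a bi-infinite gallery through $C$. Let $(H_i)_{i\in\Z}$ be the sequence of walls that it crosses. An index $i$ is a \emph{backtrack} if the next wall of the same color as $H_i$ in this sequence is $H_i$ itself. Shifting the sequence by $mn$ amounts to applying an element of $\Gamma$, which preserves each color. Let $\kappa(\beta)$ be the number of backtracks modulo $mn$.

\begin{lemma}\label{lem:kappa}
The number $\kappa(\beta)$ depends only on the cyclic class of $\beta$. Moreover:
\begin{enumerate}
\item $\kappa(\beta^p)=p\kappa(\beta)$ for all $p\geq1$;
\item $\kappa(\beta)\leq m^2$ if $\beta$ is reduced;
\item $\kappa(\beta)=0$ if and only if $\beta$ is a reduced word for a straight element.
\end{enumerate}
\end{lemma}
\begin{proof}
Rotating $\beta$ shifts the indices and moves all walls by one element of $W$. A braid move reverses, in each period, a block of distinct walls with a common point. These walls have distinct colors, so the subsequence of each color is unchanged. This proves the invariance, and (1) is clear.

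If $\beta$ is reduced, then two crossings of the same wall lie in different copies of $\beta$. For each color and each boundary between two copies, at most one pair of consecutive walls of that color straddles the boundary. There are at most $m$ colors, and there are $m$ boundaries modulo $mn$. This gives (2).

For (3), note that all powers of $\beta$ are reduced if and only if the walls $H_i$ are distinct. In that case $\kappa(\beta)=0$. Otherwise, choose $i<j$ with $H_i=H_j$ and $j-i$ minimal. Suppose that some $H_k$ with $i<k<j$ has the same color. Then $H_i$ lies on one side of $H_k$, so $H_k$ is crossed at least twice between $i$ and $j$. This contradicts minimality, so $i$ is a backtrack.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:logder}}
Let $\Xi_n$ be the part of $\Xi$ of length $n$, and let $\Xi_n'$ be the part of $\Xi_n$ formed by the classes with $\kappa>0$. We first show that $\Xi'_n$ has trace zero in $\rho$.

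For a prime $p$, let $F_p:\Ccal\to\Ccal$ be the linear map sending $\langle\beta\rangle$ to $\langle\beta^p\rangle$. We claim that
\begin{equation}\label{eq:frob}
\Xi_{np}-F_p(\Xi_n)\in p\,\Ccal.
\end{equation}
By induction on length, every element of $\Acal$ with constant term $1$ is a convergent product of factors $(1-\beta)^{\pm1}$, where $\beta$ is a nontrivial positive braid. It thus suffices to check~\eqref{eq:frob} with $\Xi$ replaced by $-\Lcal(1-\beta)=\ell(\beta)\sum_{j\geq1}\langle\beta^j\rangle$. In that case, the difference is zero unless $\ell(\beta)$ divides $np$ but not $n$, and then $p$ divides $\ell(\beta)$.

Let $p>m^2$. By Lemmas~\ref{lem:reduced} and~\ref{lem:kappa}, $\Xi_{np}$ involves no classes with $\kappa>m^2$, while the part of $F_p(\Xi_n)$ with $\kappa>m^2$ is $F_p(\Xi'_n)$. Hence $F_p(\Xi'_n)\in p\,\Ccal$.

Let $\Ocal\subset\CC$ be the ring generated by the entries of the matrices $T_s$, and let $\tau\in\Ocal$ be the trace of $\Xi'_n$ in $\rho$. Every square matrix $X$ over $\Ocal$ satisfies $\tr(X^p)-(\tr X)^p\in p\Ocal$. Therefore $\tau^p\in p\Ocal$. If $\tau\neq0$, then all primes $p>m^2$ are invertible in $\Ocal[1/\tau]$. But by generic freeness, only finitely many primes are invertible in a finitely generated subring of $\CC$. Thus $\tau=0$.

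By Lemma~\ref{lem:kappa}(3), the remaining cyclic classes are the straight classes. They consist of reduced braids, so their coefficients can be computed modulo the $\partial$-stable ideal of combinations of non-reduced braids. Modulo this ideal, $t_{w_K}P_S$ is the sum of $t_x$ over all $x$ with $K\subset\Des(x)$. Consequently, $P_S^{-1}$ is congruent to $\sum_K(-1)^{|K|}t_{w_K}$, where $K$ runs over the spherical subsets. Since $\Lcal(P_S)=-\langle\partial(P_S^{-1})P_S\rangle$, the coefficient of $[g]$ in $\Lcal(P_S)$ is
\[
\sum_{x\in[g]}\ \sum_{K\subset\Des(x)}(-1)^{|K|-1}\ell(w_K).
\]
By Corollary~\ref{cor:chi}, this equals $\xi(g)$.\qed

\section{The Euler product}\label{sec:product}
In this section, $W$ is infinite and irreducible. We determine the groups $Z(g)$ and finish the proofs of the product formulas.

\subsection{Centralizers}
We use the following result.

\begin{theorem}[{\cite[Corollary~6.3.10]{Kra}}]\label{thm:krammer}
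Let $W$ be indefinite, and suppose that $g\in W$ lies in no conjugate of a subgroup $W_J$ with $J\neq S$. Then $\langle g\rangle$ has finite index in the centralizer of $g$.
\end{theorem}

\begin{lemma}\label{lem:Zindef}
If $W$ is indefinite and $g$ is straight with support $S$, then $Z(g)\cong\Z$.
\end{lemma}
\begin{proof}
Suppose that $g\in vW_Jv^{-1}$. A rising root changes sign along the chambers $g^kvC$, so it lies in the span of the roots $v\alpha_s$, $s\in J$. On the other hand, $A$ contains $-N(g)$. This set spans $V$, since the first occurrences of the letters in a reduced word for $g$ give roots that are triangular with respect to the simple roots. So $J=S$. By Theorem~\ref{thm:krammer}, the torsion-free group $Z(g)$ is virtually infinite cyclic, and hence infinite cyclic.
\end{proof}

Now let $W$ be affine. Then $U$ is the cone over the Euclidean space of Section~\ref{sec:main_affine}, and the roots are positive multiples of the affine functions $a+j$, where $a\in\Phi_0$ and $j\in\Z$. The \emph{Newton vector} $\nu$ of $g\in W$ is defined by the condition that some power $g^k$, $k\geq1$, is the translation by $k\nu$. The root $a+j$ is rising if and only if $\langle a,\nu\rangle>0$. Counting the orbits of $g^k$ and dividing by $k$, we get
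\begin{equation}\label{eq:newton}
|\langle g\rangle\backslash A|=\sum_{a\in\Phi_0:\ \langle a,\nu\rangle>0}\langle a,\nu\rangle.
\end{equation}
A pair $(g,R)$ is admissible if and only if $R$ is the set of roots with $\langle a,\nu\rangle=0$ that are positive on some $g$-invariant region of the arrangement of walls parallel to $\nu$.

\begin{lemma}\label{lem:Zaffine}
Let $W$ be affine, and let $(g,R)$ be admissible with $\nu$ dominant. Let $Q^\vee_\nu$ be spanned by the coroots $a_j^\vee$ with $\langle a_j,\nu\rangle=0$. Taking the translation part gives an isomorphism $Z\cong Q^\vee/Q^\vee_\nu$.
\end{lemma}
\begin{proof}
Let $W_\nu\subset W_0$ be the stabilizer of $\nu$. The centralizer of $g$ lies in $Q^\vee\rtimes W_\nu$. The normal subgroup $Q^\vee_\nu\rtimes W_\nu$ acts simply transitively on the regions of the arrangement of walls parallel to $\nu$. So the stabilizer of $R$ in $Q^\vee\rtimes W_\nu$ maps isomorphically onto $Q^\vee/Q^\vee_\nu$. This stabilizer is abelian and contains $g$, so it equals $Z$.
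\end{proof}

\subsection{Proof of Theorems~\ref{thm:affine} and~\ref{thm:indef}}
Let $g$ be straight with support $S$. By Lemmas~\ref{lem:Zindef} and~\ref{lem:Zaffine}, the group $Z=Z(g)$ is free abelian of finite rank. Each $Z$-orbit in $A$ is a finite union of infinite $\langle g\rangle$-orbits, so $Z_\alpha$ has rank one less than $Z$. Since a torus of positive dimension has Euler characteristic zero,
\begin{equation}\label{eq:xi}
\xi(g)=\begin{cases}|Z\backslash A|,&\text{if }Z\cong\Z,\\0,&\text{otherwise.}\end{cases}
\end{equation}

We have $R(g^k)=R(g)$ for $k\geq1$. The group $Z(g^k)$ is abelian and contains $g$, so $Z(g^k)=Z(g)$. Call a straight element $h$ with support $S$ \emph{prime} if $Z(h)=\langle h\rangle$. By Lemma~\ref{lem:cells}(2) and~\eqref{eq:conj}, the pair $(g,Z(g))$ is determined by $[g]$ up to conjugation. So being prime is a property of $[h]$, and the map $([h],k)\mapsto[h^k]$ is injective for prime $h$ and $k\geq1$.

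The image of this map consists of all classes $[g]$ with support $S$ and $Z(g)\cong\Z$. Indeed, write $Z(g)=\langle g_0\rangle$ and $g=g_0^k$ with $k\geq1$. The pair $(g_0,R(g))$ is admissible. By Proposition~\ref{prop:flow}, its set $Y$ contains a chamber $vC$. By~\eqref{eq:conj}, the element $h=v^{-1}g_0v$ is straight, $Z(h)=\langle h\rangle$, and $[h^k]=[g]$.

For prime $h$, equations~\eqref{eq:xi} and~\eqref{eq:conj} give $\xi(h^k)=\ell(h)$. Proposition~\ref{prop:logder} now reads
\[
u\frac d{du}\log\Alt_S(\rho,u)=\sum_{[h]\text{ prime}}\ \sum_{k\geq1}\ell(h)\,u^{k\ell(h)}\tr T_h^k.
\]
Since $\Alt_S(\rho,0)=1$, we conclude that
\[
\Alt_S(\rho,u)=\prod_{[h]\text{ prime}}\det\big(1-u^{\ell(h)}T_h\big)^{-1}.
\]

It remains to list the prime classes. If $w$ is straight then $w\in Z(w^k)$, so prime classes are primitive. For indefinite $W$, every straight class with support $S$ is a power of a prime class by Lemma~\ref{lem:Zindef}. This proves Theorem~\ref{thm:indef}.

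Let $W$ be affine. Every straight element has support $S$, as the proper parabolic subgroups are finite. Since $g_i$ preserves a tube, its Newton vector $\nu_i$ is parallel to $\omega_i$. Also, $\nu_i-a_i^\vee$ lies in the span of the other simple coroots. So $\nu_i$ is the orthogonal projection of $a_i^\vee$ to the line through $\omega_i$, and it is a positive multiple of $\omega_i$. In particular, $g_1,\dots,g_n$ are pairwise non-conjugate.

By Lemma~\ref{lem:Zaffine}, an admissible pair $(g,R)$ with dominant $\nu$ has $Z=\langle g\rangle$ if and only if, for some $i$, the vector $\nu$ is a positive multiple of $\omega_i$ and $g$ maps to the class of $a_i^\vee$. This means that $g=g_i$ for the tube given by $R$. By Proposition~\ref{prop:flow} and~\eqref{eq:conj}, each $g_i$ is conjugate to a straight element $w_i$, and $[w_1],\dots,[w_n]$ are all the prime classes.

Finally, the sum of the roots $a$ with $\langle a,\omega_i\rangle>0$ is fixed by the reflections in $a_j$, $j\neq i$. It therefore takes the same value on $\nu_i$ and on $a_i^\vee$, and~\eqref{eq:newton} gives $\ell(w_i)=d_i$.\qed

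\begin{remark}
For an affine permutation $g$, the rank of $Z(g)$ is one less than the number of distinct slopes of its cycles. The tori that make $\xi(g)$ vanish come from sliding the cycles of different slopes past each other, which is the block-shifting of~\cite[Section~5.4]{GG}.
\end{remark}

\section{Growth of indefinite groups}\label{sec:growth}
Let $W$ be indefinite. Let $\pi_n$ be the number of primitive straight classes of length $n$ with support $S$. The coefficient of $u^n$ in $u\frac d{du}\log\Alt_S(u)$ is
\begin{equation}\label{eq:psi}
\psi_n=\sum_{d\mid n}d\pi_d=\sum_{[g]}|Z(g)\backslash A(g)|,
\end{equation}
where $[g]$ runs over the straight classes of length $n$ with support $S$. We need a lower bound on $\psi_n$ that holds for every large $n$.

\subsection{Preliminaries}
Fix a Coxeter element $c$, that is, a product of all elements of $S$ in some order. Let $\bar V$ be the quotient of $V$ by the radical of $B$. We use three known results.
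\begin{enumerate}
\item[(F1)] The element $c$ is straight~\cite{Spe}.
\item[(F2)] Call a wall \emph{elementary} if no other wall separates it from $C$. There are finitely many elementary walls~\cite{BH}.
\item[(F3)] The image of $W$ in the orthogonal group of $\bar V$ is Zariski dense~\cite{BdlH}.
\end{enumerate}
We have $\dim\bar V\geq3$, since $|S|\geq3$ and an indefinite plane does not contain three unit vectors with pairwise nonpositive products. So the quadric $\{B(v,v)=1\}\subset\bar V$ is irreducible, and the image of $\Phi$ is Zariski dense in it by (F3). In particular, this image is not covered by finitely many proper subspaces of $\bar V$.

\begin{lemma}\label{lem:coxeter}
The element $c$ has no periodic roots, and $R(c)\neq\emptyset$.
\end{lemma}
\begin{proof}
A periodic root lies in $\pm R(c)$. Summing over its orbit gives, up to sign, a nonzero nonnegative combination of simple roots fixed by $c$. A vector fixed by $c$ is fixed by every $s\in S$, because each $s$ changes only its own coordinate. So this vector lies in the radical of $B$. By the Perron--Frobenius theorem, $W$ is affine, a contradiction.

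Suppose that $R(c)=\emptyset$. Then $\Phi=\pm A(c)$ is a finite union of $\langle c\rangle$-orbits, so $B(v,cv)$ takes finitely many values on $\Phi$. By density, it is constant on the quadric, and thus $c+c^{-1}$ acts on $\bar V$ by a scalar. Each orbit then spans at most a plane in $\bar V$, again a contradiction.
\end{proof}

\subsection{Gluing reduced words}
Let $k_0$ be the number of elementary walls, and set $z:=c^{k_0}$.

\begin{lemma}\label{lem:glue}
If the products $xz$ and $zy$ are reduced, then so is $xzy$.
\end{lemma}
\begin{proof}
Concatenate minimal galleries through the chambers $x^{-1}C,C,cC,\dots,zC,zyC$. If $xzy$ is not reduced, then some wall $H$ is crossed twice; choose the two crossings as close as possible. By assumption, the first crossing precedes $C$ and the second follows $zC$. A wall separating $H$ from $c^kC$, for $0\leq k\leq k_0$, would be crossed twice between them. So the $k_0+1$ walls $c^{-k}H$ are elementary. They are distinct by Lemma~\ref{lem:coxeter}, a contradiction.
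\end{proof}

The product $zz$ is reduced. Applying Lemma~\ref{lem:glue} twice, we see that $xy$ is reduced whenever $z$ is a suffix of $x$ and a prefix of $y$. Let $\Ecal$ be the set of elements having $z$ both as a prefix and as a suffix. Then $\Ecal$ is closed under multiplication, and lengths add. In particular, every element of $\Ecal$ is straight with support $S$.

Recall that the Demazure product $x*y$ of $x,y\in W$ has $x$ as a prefix, has $y$ as a suffix, and has length at most $\ell(x)+\ell(y)$. Thus for every $x\in W$,
\begin{equation}\label{eq:demazure}
z*x*z=pxq\in\Ecal,\qquad\text{where $pxq$ is reduced and }\ell(p),\ell(q)\leq\ell(z).
\end{equation}

\begin{lemma}\label{lem:lengths}
The set $\Ecal$ contains elements of every sufficiently large length.
\end{lemma}
\begin{proof}
Since $c^k\in\Ecal$ for $k\geq k_0$, it suffices to find an element of $\Ecal$ whose length is $1$ modulo $|S|$. The set $R(c)$ is nonempty, so its cone $\Omega$ contains $C$ but does not contain all chambers. Choose $v\in W$ and $s\in S$ with $vC\subset\Omega$ and $v\alpha_s\in R(c)$.

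The walls separating $C$ from $vC$ belong to rising roots. For large $k$, they therefore all separate $c^{-k}C$ from $c^kC$. Since $C$ lies on a minimal gallery between these two chambers, so does $vC$. Set $x:=zc^kv$ and $y:=v^{-1}c^kz$. Then $z$ is a prefix of $x$ and a suffix of $y$, and the product $xy=c^{2k+2k_0}$ is reduced.

The roots $\beta:=x\alpha_s$ and $(xy)^{-1}\beta=y^{-1}\alpha_s$ lie in $R(c)$, so both are positive. Hence multiplying $xy$ on the left by the reflection $xsx^{-1}$ in $\beta$ increases its length. Thus $\ell(xsy)=\ell(x)+1+\ell(y)$, and $xsy\in\Ecal$ is the required element.
\end{proof}

\subsection{Counting straight classes}
A straight class of length $n$ may have more than $n$ elements. We control this by a marker, built from the colors of Section~\ref{sec:colors}.

\begin{lemma}\label{lem:marker}
There exists $f\in\Ecal$ such that the roots of some single color in $N(f)$ span $\bar V$.
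\end{lemma}
\begin{proof}
For $x\in W$ and a color $i$, let $V_i(x)\subset\bar V$ be spanned by the roots of color $i$ in $N(x)$. Choose $x$ maximizing $\sum_i\dim V_i(x)$. Replacing $x$ by $x*z$, we may assume that $z$ is a suffix of $x$.

Let $w\in W$, and write $z*w=pw$ with $\ell(p)\leq\ell(z)$. The product $xpw$ is reduced, so by maximality the image of $xpN(w)$ lies in $\bigcup_iV_i(x)$. Every positive root lies in some $N(w)$. Hence the finitely many subspaces $(xp)^{-1}V_i(x)$ cover the image of $\Phi$, and some $V_i(x)$ equals $\bar V$. The element $f:=z*x$ lies in $\Ecal$, and $N(f)$ contains a $W$-translate of $N(x)$.
\end{proof}

\begin{lemma}\label{lem:few}
For any straight $g$, at most $|Z(g)\backslash A(g)|$ elements of $[g]$ have $f$ as a prefix.
\end{lemma}
\begin{proof}
Two rising roots of the same color have disjoint walls. Both are negative on $g^kC$ for $k\ll0$, and both are positive there for $k\gg0$. So their positive half-spaces in $U$ are nested. Thus the rising roots of each color are totally ordered by inclusion of half-spaces.

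Let $\beta_1,\dots,\beta_r$ be all roots in $-N(f)$ of the color given by Lemma~\ref{lem:marker}. They are rising for $f$, and we list them in the above order. Let $v\in L$ be such that $f$ is a prefix of $v^{-1}gv$. Then $v\beta_1,\dots,v\beta_r$ are exactly the roots in $A(g)$ of one color that are negative on $vC$ and positive on $vfC$. They are therefore consecutive in the total order, so $v\beta_1$ determines all of them.

The roots $\beta_i$ together with the radical of $B$ span $V$, and $W$ fixes the radical pointwise. Hence $v\beta_1$ determines $v$. The map $v\mapsto v\beta_1$ is thus injective and $Z(g)$-equivariant, and the result follows from Lemma~\ref{lem:cells}(2).
\end{proof}

\begin{proposition}\label{prop:lower}
There exist $\delta>0$ and $n_0$ such that $\psi_n\geq\delta\gamma_{n-n_0}$ for all $n\geq n_0$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:lengths}, we may fix $j_0$ and elements $y_j\in\Ecal$ of length $j$ for all $j\geq j_0$. Set $n_0:=j_0+\ell(f)+2\ell(z)$. For $x$ of length $n-n_0$, let $p,q$ be as in~\eqref{eq:demazure}. For a unique $j\geq j_0$, the element $f\cdot pxq\cdot y_j\in\Ecal$ has length $n$. This element and the pair $(p,q)$ determine $x$, and the number of such pairs is bounded. So at least $\delta\gamma_{n-n_0}$ elements of $\Ecal$ have length $n$ and prefix $f$. Now apply Lemma~\ref{lem:few} and~\eqref{eq:psi}.
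\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth} and Corollary~\ref{cor:perron}}
By~\eqref{eq:mobius}, we have $W(u)=F(u)G(u)$ for the rational functions $F:=\Alt_S(u)$ and $G:=\prod_{J\neq S}\Alt_J(u)$. Consider the coefficient of $u^n$ in $u\frac d{du}\log\Alt_J(u)$. It is zero if $W_J$ is reducible. It is bounded if $W_J$ is finite, since all zeros and poles of $\Alt_J(u)$ are then roots of unity. In all other cases it lies between $0$ and $n\gamma_n$, by Proposition~\ref{prop:logder} and~\eqref{eq:xi}. Hence $F$ and $G$ have no zeros or poles in the disk $|u|<1/\lambda$.

Let $E$ be either $F$ or $G$, and write $uE'/E=\sum_nh_nu^n$. For $|\omega|=1$, let $m_\omega(E)\in\Z$ be the order of the pole of $E$ at $1/(\lambda\omega)$, with zeros counted negatively. By partial fractions,
\begin{equation}\label{eq:partial}
h_n=\lambda^n\sum_\omega m_\omega(E)\,\omega^n+O(\theta^n)\qquad\text{for some }\theta<\lambda.
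\end{equation}
So $m_\omega(E)$ is the Ces\`aro limit of $h_n\lambda^{-n}\omega^{-n}$. Let $\eta(E):=\liminf h_n\lambda^{-n}$. For $\omega\neq1$, subtracting $\eta(E)$ from $h_n\lambda^{-n}$ does not change this limit. The triangle inequality then gives
\begin{equation}\label{eq:positivity}
|m_\omega(E)|\leq m_1(E)-\eta(E)\qquad\text{for all }\omega\neq1.
\end{equation}

We have $\eta(G)\geq0$ by the first paragraph. The sequence $\gamma_n$ is submultiplicative, so $\gamma_n\geq\lambda^n$, and Proposition~\ref{prop:lower} gives $\eta(F)>0$. By~\eqref{eq:positivity}, $m_1(F)\geq1$ and $m_1(G)\geq0$.

On the other hand, \eqref{eq:partial} shows that $\psi_n=O(\lambda^n)$. Thus $\gamma_n=O(\lambda^n)$ by Proposition~\ref{prop:lower}, and so $m_1(F)+m_1(G)\leq1$. We conclude that $m_1(F)=1$ and $m_1(G)=0$. By~\eqref{eq:positivity}, the integers $m_\omega(F)$ and $m_\omega(G)$ vanish for $\omega\neq1$. This proves part (1) of Theorem~\ref{thm:growth}. It also shows that $\psi_n=\lambda^n+O(\theta^n)$. Part (2) follows from~\eqref{eq:psi} by M\"obius inversion, after increasing $\theta$ so that $\theta\geq\sqrt\lambda$.

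The rational function $W(u)$ has integer Taylor coefficients. By Fatou's lemma, its reduced denominator can be taken in $\Z[u]$ with constant term $1$. So $\lambda$ is an algebraic integer, and the reciprocals of its Galois conjugates are poles of $W(u)$. By part (1), $\lambda$ is a Perron number.

Finally, the growth rate of an arbitrary infinite Coxeter group is the maximum of the growth rates of its infinite irreducible components, and affine components have growth rate $1$. This proves Corollary~\ref{cor:perron}.\qed

\end{document}
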